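\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\rt}{\operatorname{rt}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fx}{{\mathfrak x}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
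\newcommand{\G}{{\mathcal G}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\y}{{\mathbf y}}
\newcommand{\X}{{\mathbf X}}

\begin{document}

\title{Regular filtrations and the relation type of ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huneke asked whether the parameter ideals of a complete equidimensional local ring have bounded relation type. This fails in general, and so does the closely related strong uniform Artin--Rees property. We show that both statements become true, for all ideals, once the adic filtration is moved by a uniformly bounded amount. For a finitely generated module $M$ over an excellent $\mathbb Q$-algebra with a dualizing complex, there is an integer $N$ such that every ideal $I$ admits a filtration $I^nM\subseteq M_n\subseteq I^{n-N}M$ whose Rees module has regularity at most $N$. Over $F$-finite rings the same holds for a finite direct sum of copies of $M$. In arbitrary characteristic we prove one Artin--Rees bound for all Koszul complexes at once. We also obtain a global uniform Artin--Rees theorem for syzygies and a uniform theorem on formal functions.
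\end{abstract}

\maketitle

\section{Introduction}\label{intro}

All rings are commutative and Noetherian. Modules are finitely generated unless we say otherwise, and $I^n=R$ for $n\le 0$.

Many finiteness theorems attach an integer to an ideal, and one would like a single integer to serve for all ideals. The model is the uniform Artin--Rees theorem: given modules $L\subseteq M$, there is an integer $a$ such that
\begin{equation}\label{weakAR}
I^{n+a}M\cap L\subseteq I^nL\qquad\text{for all ideals $I$ and all $n\ge0$.}
\end{equation}
Huneke \cite{Hu} proved this for a large class of rings, which includes all local rings. Ma, McDonald, R.G. and Schwede \cite{MMRS} recently proved it for quasi-excellent rings of finite dimension.

The classical Artin--Rees lemma is an equality, and its exponent is governed by the equations of a blow-up. If $I=(x_1,\dots,x_s)$, then the Rees algebra $R[It]$ is the image of $S=R[T_1,\dots,T_s]$ under $T_j\mapsto x_jt$. The {\sl relation type} $\rt(I)$ is the least $N\ge1$ such that the kernel is generated in degrees at most $N$. When $\rt(I)=1$ we say that $I$ is of {\sl linear type}. Two natural strengthenings of \eqref{weakAR} have been studied.

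\begin{Question}\label{q}
\begin{enumerate}
\item[(a)] Given $L\subseteq M$, is there an integer $N$ with $I^nM\cap L=I^{n-N}(I^NM\cap L)$ for all ideals $I$ and all $n\ge N$?
\item[(b)] {\rm(Huneke)} In a complete equidimensional local ring, is $\rt(I)$ bounded as $I$ runs over the parameter ideals?
\end{enumerate}
\end{Question}

Part (a), the {\sl strong uniform Artin--Rees property}, holds over excellent rings when $\dim M/L\le1$ \cite{PV}. Wang \cite{W1} showed that it fails in general. Part (b) has a positive answer in dimension two \cite{W1} and for generalized Cohen--Macaulay rings \cite{Lai,W2}. For the latter, Linh and Trung \cite{LT} bounded the Castelnuovo--Mumford regularity as well. Aberbach, Ghezzi and H\`a \cite{AGH} used homology multipliers to treat a class of rings with one-dimensional non-Cohen--Macaulay locus. They also gave a counterexample in which this locus has dimension two.

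The positive results restrict the ring or the modules. Our purpose is to find what remains true without such restrictions. It turns out that the counterexamples depend on using exactly the $I$-adic filtration. There is always a nearby filtration for which both questions have a positive answer.

\begin{defn}\label{def}
An {\sl $I$-filtration} of $M$ is a descending chain of submodules $\M=\{M_n\}_{n\in\mathbb Z}$ with $M_n=M$ for $n\le0$ and $IM_n\subseteq M_{n+1}$. For a sequence $\x=x_1,\dots,x_s$ in $I$, let $K(\x;\M)_n$ be the subcomplex
$$0\to\textstyle\bigwedge^sR^s\otimes M_{n-s}\to\cdots\to R^s\otimes M_{n-1}\to M_n\to0$$
of the Koszul complex $K(\x;M)$. Let $N\ge0$, and let $\x$ generate $I$. We call $\M$ {\sl $N$-regular} if
$$H_i(K(\x;\M)_n)=0\qquad\text{for all $i\ge0$ and all $n>N+i$.}$$
\end{defn}

This says that the Rees module $\RR(\M)=\bigoplus_{n\ge0}M_nt^n$ has regularity at most $N$ (Section~\ref{filtrations}). In particular it is generated in degrees at most $N$, with relations in degrees at most $N+1$. The following is our main result. It is proved in Sections~\ref{charzero} and~\ref{charp}.

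\begin{thm}\label{main}
Let $R$ be an excellent $\mathbb Q$-algebra with a dualizing complex, or an $F$-finite ring of prime characteristic. Let $L\subseteq M$ be $R$-modules. Then there is an integer $N$ with the following property. For every ideal $I$ there are an integer $r\ge1$, with $r=1$ in characteristic zero, and an $I$-filtration $\M=\{M_n\}$ of $M^{\oplus r}$ such that:
\begin{enumerate}
\item $I^nM^{\oplus r}\subseteq M_n\subseteq I^{n-N}M^{\oplus r}$ for all $n$;
\item $\M$ is $N$-regular;
\item $M_n\cap L^{\oplus r}=I^{n-N}(M_N\cap L^{\oplus r})$ for all $n\ge N$.
\end{enumerate}
The same conclusion holds for the $\mm$-primary ideals of an arbitrary local ring $(R,\mm)$ that contains a field.
\end{thm}

No assumption is made on depth, on equidimensionality or on the number of generators of $I$. The proof does not use \eqref{weakAR}, which follows from (1) and (3).

Our second theorem concerns the adic filtration itself and allows mixed characteristic. Write $Z_i(\x;M)$ for the Koszul cycles and $\partial$ for the Koszul differential.

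\begin{thm}\label{main2}
Let $R$ be local, or quasi-excellent of finite dimension, and let $M$ be an $R$-module. There is an integer $h$ such that for every finite sequence $\x$ in $R$, with $I=(\x)$,
\begin{equation}\label{koszulAR}
Z_i(\x;M)\cap I^{n+h}K_i(\x;M)\subseteq\partial\big(I^nK_{i+1}(\x;M)\big)\qquad\text{for all $i\ge1$, $n\ge0$.}
\end{equation}
\end{thm}

For $M=R$ and $i=1$, the containment \eqref{koszulAR} holds with $h=1$ for all $n\ge N-1$ if and only if $\rt(I)\le N$; see \eqref{tor}. So Theorem~\ref{main2} is to Question~\ref{q}(b) what \eqref{weakAR} is to Question~\ref{q}(a). In contrast to \eqref{weakAR}, the complex varies along with the ideal, and its length is unbounded.

The method of Theorem~\ref{main2} has three further applications, given in Section~\ref{applications}.
\begin{itemize}
\item Aberbach, Hosry and Striuli \cite{AHS} answered a question of Eisenbud and Huneke \cite{EH} by proving a uniform Artin--Rees theorem for $d$-th syzygies over a local ring of dimension $d$. We extend it to quasi-excellent rings of finite dimension, and we replace $d$ by the analytic spread (Theorem~\ref{syz}).
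\item Grothendieck's theorem on formal functions holds with a bound that does not depend on the ideal (Theorem~\ref{formal}).
\item In a local ring with infinite residue field there is an integer $C$ such that, for every $\mm$-primary ideal $I$, some parameter ideal of linear type lies between $I^C$ and $I$ (Theorem~\ref{linear}).
\end{itemize}

We outline the proof of Theorem~\ref{main}. Regular filtrations on a submodule and on the quotient can be glued, at the cost of a shift that depends only on their regularities (Lemma~\ref{glue}). This reduces the problem to a domain $D$, and allows us to assume it solved for torsion $D$-modules. In characteristic zero the multiplier submodules of the powers of $I$ give a regular filtration on one fixed ideal of $D$. In characteristic $p$ the necessary vanishing theorem is not available, and we use a contraction instead. Pushing forward by Frobenius essentially divides the regularity by $p$. Gluing on a fixed torsion module then brings us back to a free $D$-module, and adds only a constant. After enough repetitions the regularity no longer depends on $I$.

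Several ingredients are due to others. The exactness of the Skoda complex, which is the content of Section~\ref{charzero}, goes back to Lipman \cite{Li} and to Ein and Lazarsfeld (see \cite[\S9.6]{Laz}). Multiplier ideals were applied to \eqref{weakAR} in \cite{ELSV}. The link between relation type and Artin--Rees numbers that underlies Lemma~\ref{glue} is from \cite{W1,PV}. The comparison of a Frobenius pushforward with a free module is familiar from \cite{Mo}. For one fixed sequence, \eqref{koszulAR} is classical \cite{Se}. Specialized resolutions of the powers of an ideal of variables, which appear in Section~\ref{applications}, are the main tool of \cite{MMRS}.

We do not know whether one can take $r=1$ in prime characteristic, or whether Theorem~\ref{main} holds in mixed characteristic. Section~\ref{example} shows the theorem at work in a case where everything is explicit, and is a good place to begin.

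\section{Bounded relation type fails only by a shift}\label{example}

In this section we return to the counterexample of \cite[Example 2.1]{AGH}. Its high-degree relations disappear when the filtration is moved by at most one step.

\begin{example}
Let $R=k[[x,y,z,w]]/(w^2,wz)$ and $I=(x^{m-1}y+z^m,x^m,y^m)$. This is a parameter ideal, and $\rt(I)\ge m$ by \cite{AGH}. For every $m\ge 1$, the ring $R$ has a $1$-regular $I$-filtration with $I^n\subseteq M_n\subseteq I^{n-1}$.
\end{example}

\begin{proof}
Put $A=k[[x,y,z]]$, $V=k[[x,y]]$ and $\nn=(x,y)V$, so that $R=A\oplus Vw$. Let $J\subseteq A$ be generated by the three given elements. The ideals
$$M_n=J^n\oplus\nn^{mn}w$$
form an $I$-filtration, and the complexes of Definition~\ref{def} split into two summands. The first summand is $0$-regular, since $J$ is generated by a regular sequence. For the second, the complex
$$0\to\nn^{m(n-2)}\to(\nn^{m(n-1)})^{\oplus2}\to\nn^{mn}\to0$$
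on $x^m,y^m$ is exact for $n\ge2$. Adjoining the third generator forms a mapping cone of the complexes with indices $n-1$ and $n$. Its $i$-th homology therefore vanishes for $n>i+1$. In particular $M_n=I^{n-1}M_1$ for $n\ge1$.
\end{proof}

\section{Regular filtrations and Koszul homology}\label{filtrations}

Here we collect the basic properties of regular filtrations. Let $\M$ be an $I$-filtration of $M$, let $\x=x_1,\dots,x_s$ generate $I$, with $s\ge1$, and let $S=R[T_1,\dots,T_s]$. Then $\RR(\M)$ is a graded $S$-module. Computing Tor with the Koszul complex on $T_1,\dots,T_s$ gives
\begin{equation}\label{tor}
H_i(K(\x;\M)_n)=\Tor^S_i(\RR(\M),R)_n\qquad\text{for }n>i.
\end{equation}

Let $\y=y_1,\dots,y_k$ be another sequence in $I$. An elementary change of basis of $R^{s+k}$ turns $(\x,\y)$ into $(\x,0,\dots,0)$. Hence
\begin{equation}\label{add}
H_i(K(\x,\y;\M)_n)\cong\bigoplus_j\textstyle\bigwedge^jR^k\otimes H_{i-j}(K(\x;\M)_{n-j}),
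\end{equation}
compatibly with the maps induced by the inclusions $M_{n+1}\subseteq M_n$. It follows that $N$-regularity does not depend on the generators. A finite direct sum of $N$-regular filtrations is $N$-regular. By \eqref{tor}, the $I$-adic filtration is $N$-regular for some $N$ that depends on $I$.

\begin{lemma}\label{basic}
Suppose that $\M$ is $N$-regular. Then $M_n=I^{n-N}M_N$ for $n\ge N$, and $I^nM\subseteq M_n\subseteq I^{n-N}M$ for all $n$. The kernel of the surjection
$$\bigoplus_{n=0}^NM_n\otimes_RS(-n)\longrightarrow\RR(\M)$$
is generated in degrees at most $N+1$.
\end{lemma}

\begin{proof}
The vanishing of $H_0$ says that $M_n=IM_{n-1}$ for $n>N$. This gives the first two assertions. Let $Q$ be the kernel. In degrees greater than $N$, the module $Q/S_+Q$ is a quotient of $\Tor^S_1(\RR(\M),R)$. By \eqref{tor} the latter vanishes in degrees greater than $N+1$.
\end{proof}

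For $\pp\in\Spec R$ put $R(\pp)=R[u]_{\pp R[u]}$, where $u$ is a variable. This ring is faithfully flat over $R_\pp$, has the same dimension, and has infinite residue field. So every proper ideal of $R(\pp)$ has a reduction generated by at most $\dim R_\pp$ elements. Inclusions of submodules and vanishing of maps can be tested over the rings $R(\pp)$. When $\dim R$ is finite we write
$$\delta=\max\{1,\dim R\}.$$

The next lemma is standard. We include a proof because the base ring is not a field.

\begin{lemma}\label{lc}
Put $H^j=H^j_{S_+}(\RR(\M))$.
\begin{enumerate}
\item If $\dim R$ is finite, then $H^j=0$ for $j>\delta$.
\item $\M$ is $N$-regular if and only if $H^j_n=0$ for all $j$ and all $n>N-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $S$ acts through $R[It]$. Over $R(\pp)$, the ideal $I$ is the unit ideal or has a reduction with at most $\delta$ generators. So the irrelevant ideal of the Rees algebra is generated by at most $\delta$ elements up to radical.

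(2) Tensor the Koszul and \v Cech complexes on $T_1,\dots,T_s$ with $\RR(\M)$. Since Koszul homology is killed by $S_+$, we get in each degree $n$ a spectral sequence
$$E^1_{k,j}=\textstyle\bigwedge^kR^s\otimes H^j_{n-k}\ \Longrightarrow\ \Tor^S_{k-j}(\RR(\M),R)_n,$$
whose $e$-th differential goes from $(k,j)$ to $(k-e,j-e+1)$. If $H^j_m=0$ for $m>N-j$, then all terms with $k-j=i$ vanish for $n>N+i$. So $\M$ is $N$-regular.

Conversely, let $\M$ be $N$-regular. Then $\RR(\M)$ is finitely generated, so $H^j_m=0$ for $m\gg0$. If some $H^j$ is nonzero, choose $H^j_m\ne0$ with $m+j$ maximal. In degree $n=m+s$, the term $E^1_{s,j}$ receives no differential. Its differentials land in zero modules, by maximality. Hence $\Tor^S_{s-j}(\RR(\M),R)_{m+s}\ne0$, and so $m+j\le N$.
\end{proof}

\section{An application of regular filtrations to the Artin--Rees lemma}\label{gluing}

In this section we glue regular filtrations along an exact sequence, and we use this to reduce Theorem~\ref{main} to domains. The point is that the shift in the next lemma depends on neither the ideal nor the extension.

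\begin{lemma}\label{glue}
Let $0\to M'\to M\stackrel{\pi}{\to}M''\to0$ be exact. Let $\M'=\{M'_n\}$ be an $a$-regular $I$-filtration of $M'$, and let $\M''=\{M''_n\}$ be a $b$-regular $I$-filtration of $M''$. Then $M$ has an $(a+b+1)$-regular $I$-filtration $\M=\{M_n\}$ with
$$\pi(M_n)=M''_n\quad\text{and}\quad M_n\cap M'=M'_{n-b-1}\qquad\text{for all }n.$$
\end{lemma}

\begin{proof}
Put $P=\pi^{-1}(M''_b)$. By Lemma~\ref{basic}, $\pi(I^mP)=M''_{b+m}$ for $m\ge0$. We claim that
\begin{equation}\label{claim}
I^mP\cap M'\subseteq I(I^{m-1}P\cap M')\qquad\text{for }m\ge2.
\end{equation}
Let $z$ belong to the left side, and write $z=\partial\xi$ with $\xi\in R^s\otimes I^{m-1}P$. Then $\pi(\xi)$ is a $1$-cycle of $K(\x;\M'')_{b+m}$. It is a boundary there, because $b+m>b+1$. So there is $\eta\in\bigwedge^2R^s\otimes I^{m-2}P$ with $\pi(\xi-\partial\eta)=0$. The entries of $\xi-\partial\eta$ lie in $I^{m-1}P\cap M'$, and $z=\partial(\xi-\partial\eta)$. This proves \eqref{claim}. By induction,
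\begin{equation}\label{claim2}
I^mP\cap M'\subseteq I^{m-1}M'\subseteq M'_{m-1}\qquad\text{for }m\ge0.
\end{equation}

Now define
$$M_n=\pi^{-1}(M''_n)\quad\text{for }n\le b,\qquad M_n=I^{n-b}P+M'_{n-b-1}\quad\text{for }n\ge b.$$
Both formulas give $M_b=P$. This is an $I$-filtration, and $\pi(M_n)=M''_n$. By \eqref{claim2}, $M_n\cap M'=M'_{n-b-1}$. We therefore have exact sequences of complexes
$$0\to K(\x;\M')_{n-b-1}\to K(\x;\M)_n\to K(\x;\M'')_n\to0.$$
The two outer complexes have no $i$-th homology when $n>a+b+1+i$. Hence the middle one has none.
\end{proof}

\begin{defn}
A module $M$ is {\sl uniformly regular} if there is an integer $N$ such that, for every ideal $I$, some $M^{\oplus r}$ with $r\ge1$ has an $N$-regular $I$-filtration. It is {\sl strictly uniformly regular} if one can always take $r=1$.
\end{defn}

Note that $r$ can be replaced by any multiple of itself.

\begin{pro}\label{devissage}
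The following statements hold. They also hold with ``strictly'' inserted throughout, and then $r=1$ in {\rm(1)}.
\begin{enumerate}
\item If $L\subseteq M$, and $L$ and $M/L$ are uniformly regular, then $M$ is uniformly regular and the conclusion of Theorem~\ref{main} holds for $L\subseteq M$.
\item Suppose that for each prime $\pp$, the module $R/\pp$ is uniformly regular provided that all torsion $R/\pp$-modules are. Then every $R$-module is uniformly regular.
\end{enumerate}
\end{pro}

\begin{proof}
(1) Let $a$ and $b$ be the constants for $L$ and $M/L$, and put $N=a+b+1$. Given $I$, choose one $r$ for both modules, and apply Lemma~\ref{glue} to $L^{\oplus r}\subseteq M^{\oplus r}$. The resulting filtration is $N$-regular. So is the filtration it induces on $L^{\oplus r}$, which is an $a$-regular filtration shifted by $b+1$. Apply Lemma~\ref{basic} to both.

(2) By (1) and prime filtrations, it is enough to treat the modules $R/\pp$. Suppose that one of them is not uniformly regular, and take $\pp$ maximal with this property. A torsion $R/\pp$-module has a finite filtration with factors $R/\pp'$, where $\pp'\supsetneq\pp$. So it is uniformly regular, and this contradicts the hypothesis.
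\end{proof}

\section{Relation type in rings of characteristic zero}\label{charzero}

We now treat excellent $\mathbb Q$-algebras with a dualizing complex. Such rings have finite dimension. Let $D$ be a domain of this kind. For a regular integral scheme $Y$ that is proper and birational over $\Spec D$, let $\omega_Y$ be the canonical sheaf obtained from a fixed dualizing complex of $D$. We need three known results.
\begin{itemize}
\item Every integral scheme of finite type over $D$ has a resolution of singularities (Hironaka, and Temkin \cite{Te} in this generality).
\item If $g\colon Y\to Y_0$ is a proper birational map between two regular schemes as above, then $g_*\omega_Y=\omega_{Y_0}$ \cite[\S4]{LiT}.
\item If $\LL$ is a globally generated invertible sheaf on $Y$, then $H^j(Y,\omega_Y\otimes\LL)=0$ for $j>0$. This is relative Kawamata--Viehweg vanishing for a birational map, proved in this generality by Murayama \cite[Theorem A]{Mu}.
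\end{itemize}

\begin{thm}\label{zero}
Over an excellent $\mathbb Q$-algebra $R$ with a dualizing complex, every module is strictly uniformly regular.
\end{thm}

\begin{proof}
Let $D=R/\pp$. By Proposition~\ref{devissage}(2) we may assume that all torsion $D$-modules are strictly uniformly regular. Fix a resolution $Y_0\to\Spec D$ and put $W=H^0(Y_0,\omega_{Y_0})$. This module is torsion-free of rank one, so we can identify it with a nonzero ideal of $D$. Since $D/W$ is torsion, it suffices by Proposition~\ref{devissage}(1) to find a $\delta$-regular $I$-filtration of $W$ for each ideal $I=(\x)$.

If $ID=0$, take $W_n=0$ for $n\ge1$. Otherwise let $Y$ be a resolution of the blow-up of $I\OO_{Y_0}$. Then $\LL=I\OO_Y$ is invertible and is generated by $\x$. Put
$$W_n=H^0(Y,\omega_Y\otimes\LL^n)\qquad\text{for }n\ge0.$$
We have $W_0=W$. So these modules, with $W_n=W$ for $n<0$, form an $I$-filtration of $W$.

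Fix $i\ge0$ and $n>\delta+i$. The Koszul complex on $\x$ with terms
$$\mathcal C_k=\textstyle\bigwedge^kR^s\otimes\omega_Y\otimes\LL^{n-k}$$
is exact, because $\x$ generates $\LL$. Let $\mathcal Z_k$ be its sheaves of cycles, so that the sequences $0\to\mathcal Z_{k+1}\to\mathcal C_{k+1}\to\mathcal Z_k\to0$ are exact. For $k\le i+\delta+1$ we have $n-k\ge0$, and so $\mathcal C_k$ has no higher cohomology. We obtain injections
$$H_i(K(\x;\{W_m\})_n)\hookrightarrow H^1(Y,\mathcal Z_{i+1})\hookrightarrow H^2(Y,\mathcal Z_{i+2})\hookrightarrow\cdots\hookrightarrow H^{\delta+1}(Y,\mathcal Z_{i+\delta+1}).$$
The last group is zero, since $\dim Y\le\delta$.
\end{proof}

\section{Relation type in rings of prime characteristic}\label{charp}

In this section we give the contraction argument and complete the proof of Theorem~\ref{main}. Let $R$ be $F$-finite of characteristic $p$. Then $\dim R$ is finite \cite{Ku}. Write $F_*M$ for $M$ with scalars restricted along the Frobenius map. If $\M=\{M_n\}$ is an $I$-filtration of $M$, then
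$$F_*\M=\{F_*(M_{pn})\}_n$$
is an $I$-filtration of $F_*M$, because $x^pM_{pn}\subseteq M_{pn+p}$ for $x\in I$.

\begin{lemma}\label{frob}
If $\M$ is $N$-regular, then $F_*\M$ is $(\lfloor N/p\rfloor+\delta)$-regular.
\end{lemma}

\begin{proof}
The degree $n$ part of the \v Cech complex of $\RR(F_*\M)$ on $T_1,\dots,T_s$ is the degree $pn$ part of the \v Cech complex of $\RR(\M)$ on $T_1^p,\dots,T_s^p$. Hence, as abelian groups,
$$H^j_{S_+}(\RR(F_*\M))_n\cong H^j_{S_+}(\RR(\M))_{pn}.$$
By Lemma~\ref{lc} this group is zero if $pn>N$ or $j>\delta$. In particular it is zero for $n>\lfloor N/p\rfloor+\delta-j$. Apply Lemma~\ref{lc}(2) again.
\end{proof}

\begin{thm}\label{prime}
Over an $F$-finite ring, every module is uniformly regular.
\end{thm}

\begin{proof}
Let $D=R/\pp$. By Proposition~\ref{devissage}(2) we may assume that all torsion $D$-modules are uniformly regular. The $D$-module $F_*D$ is torsion-free, of some rank $\rho\ge1$. Fix an exact sequence
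\begin{equation}\label{monsky}
0\to F_*D\to D^{\oplus\rho}\to C\to0.
\end{equation}
Then $C$ is torsion, and so it is uniformly regular with some constant $b$. Put $\kappa=\delta+b+1$. None of these choices involves an ideal. We show that the constant $2\kappa$ works for $D$.

Let $I$ be an ideal. Choose $r$ such that $C^{\oplus r}$ has a $b$-regular $I$-filtration. The $I$-adic filtration of $D^{\oplus r}$ is $N_0$-regular for some $N_0$, which may be large.

Suppose that $D^{\oplus r\rho^e}$ has an $N_e$-regular $I$-filtration. By Lemma~\ref{frob}, the module $(F_*D)^{\oplus r\rho^e}$ has one that is $(\lfloor N_e/p\rfloor+\delta)$-regular. The module $C^{\oplus r\rho^e}$ has one that is $b$-regular. Apply Lemma~\ref{glue} to the direct sum of $r\rho^e$ copies of \eqref{monsky}. We find that $D^{\oplus r\rho^{e+1}}$ has an $N_{e+1}$-regular $I$-filtration, where
$$N_{e+1}=\lfloor N_e/p\rfloor+\kappa.$$
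By induction, $N_e\le2^{-e}N_0+2\kappa$. Since $N_e$ is an integer, $N_e\le2\kappa$ for large $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion follows from Theorems~\ref{zero} and~\ref{prime} and Proposition~\ref{devissage}(1).

Now let $(R,\mm)$ be a local ring containing a field, and consider $\mm$-primary ideals $I$. Every term of an $I$-filtration of $\widehat M^{\oplus r}$ has finite colength, and so it is extended from $M^{\oplus r}$. Properties (1)--(3) descend along faithfully flat maps. We may therefore assume that $R=k[[z_1,\dots,z_m]]/\fa$. This settles characteristic zero.

In characteristic $p$, let $k_\infty$ be the perfect closure of $k$. For $k\subseteq k'\subseteq k_\infty$ put $R_{k'}=k'[[z_1,\dots,z_m]]/(\fa)$. The ring $R_{k_\infty}$ is $F$-finite, and it is faithfully flat over each $R_{k'}$. Let $N$ be the constant for $L\otimes R_{k_\infty}\subseteq M\otimes R_{k_\infty}$. Given $I$, let $\{M_n\}$ be the resulting filtration of $(M\otimes R_{k_\infty})^{\oplus r}$.

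By Lemma~\ref{basic}, this filtration is determined by the images of $M_1,\dots,M_N$ in the finite-dimensional vector space $(M/I^NM)^{\oplus r}\otimes_kk_\infty$. These subspaces are defined over some finite extension $k'$ of $k$. Hence the filtration is extended from a filtration of $(M\otimes R_{k'})^{\oplus r}$, and the latter satisfies (1)--(3) by faithful flatness. Finally $R_{k'}=R\otimes_kk'$ is free over $R$. Restricting scalars gives the required filtration of $M^{\oplus r[k':k]}$.
\end{proof}

\section{Relation type in rings of arbitrary characteristic}\label{anychar}

This section contains the proof of Theorem~\ref{main2}. Here we take the uniform Artin--Rees and Brian\c con--Skoda theorems as input.

\begin{thm}[\cite{Hu,MMRS}]\label{input}
Let $A$ be a quasi-excellent ring of finite dimension. Then \eqref{weakAR} holds for every pair of $A$-modules $L\subseteq M$. If $A$ is reduced, there is an integer $c$ with $\overline{J^{n+c}}\subseteq J^n$ for all ideals $J$ and all $n$.
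\end{thm}

For rings essentially of finite type over a complete local ring, this is \cite[Theorems 4.12 and 4.13]{Hu}. So our results on local rings do not depend on \cite{MMRS}. Every ideal in a localization of $A$ is extended from $A$, and therefore the same constants work in all localizations.

A tower $\cdots\to V_{n+1}\to V_n\to\cdots$ is called {\sl $h$-null} if all the maps $V_{n+h}\to V_n$ are zero. Subquotients of an $h$-null tower are $h$-null. An extension of an $h$-null tower by an $h'$-null tower is $(h+h')$-null.

\begin{lemma}\label{reduction}
Let $A$ be quasi-excellent of finite dimension, and let $M$ be an $A$-module. There is an integer $c$ with the following property. If $\Lambda$ is a localization of $A$ and $J$ is a reduction of an ideal $I\subseteq\Lambda$, then $I^{n+c}M_\Lambda\subseteq J^nM_\Lambda$ for all $n$.
\end{lemma}

\begin{proof}
Integral closure commutes with localization, so we may take $\Lambda=A$ and $I=\overline J$. For $M=A/\pp$ the assertion follows from Theorem~\ref{input}. It remains to pass to extensions. Suppose that $c'$ works for $M'\subseteq M$ and $c''$ works for $M/M'$. Let $a$ be as in \eqref{weakAR} for $M'\subseteq M$, and put $m=n+c'+a$. Then
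$$I^{m+c''}M\subseteq J^mM+(I^mM\cap M')\subseteq J^mM+I^{n+c'}M'\subseteq J^nM.\qedhere$$
\end{proof}

We first treat sequences of a fixed length. A translation of variables turns the varying Koszul complex into a fixed one, and moves all the variation into the ideal.

\begin{lemma}\label{translate}
Let $A$ and $M$ be as in Lemma~\ref{reduction}, and fix $s\ge0$. There is an integer $a\ge0$ with the following property. Let $\Lambda$ be a localization of $A$, and let $\y=y_1,\dots,y_s$ generate an ideal $J$ of $\Lambda$. Put $B=\Lambda[X_1,\dots,X_s]$ and $\fx=(X_1,\dots,X_s)$, and let $X_j$ act on $M_\Lambda$ as $y_j$. Then:
\begin{enumerate}
\item the tower $\Tor^B_q(B/\fx^n,M_\Lambda)$ is $a$-null for each $q\ge1$;
\item for $i,n\ge0$, every $i$-cycle of $K(\y;M_\Lambda)$ with entries in $J^{n+sa+1}M_\Lambda$ is the boundary of a chain with entries in $J^nM_\Lambda$.
\end{enumerate}
\end{lemma}

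\begin{proof}
Consider the Koszul complex $K(\X;M[\X])$ over $A[\X]$. Let $a$ satisfy \eqref{weakAR} for the inclusion of the boundaries in each of its finitely many terms.

Given $\Lambda$ and $\y$, let $G_\bullet=K(\X-\y;M_\Lambda[\X])$. This is a resolution of $M_\Lambda$. Put $\Omega_0=M_\Lambda$, and for $q\ge1$ let $\Omega_q\subseteq G_{q-1}$ be the image of $G_q$. The substitution $X_j\mapsto X_j-y_j$ carries $K(\X;M_\Lambda[\X])$ to $G_\bullet$, and it carries the ideal $(\X+\y)$ to $\fx$. Therefore
\begin{equation}\label{omega}
\fx^{n+a}G_q\cap\Omega_{q+1}\subseteq\fx^n\Omega_{q+1}\qquad\text{for all }q,n\ge0.
\end{equation}

(1) Since $B/\fx^n$ is free over $\Lambda$, we have $\Tor^B_j(B/\fx^n,G_q)=0$ for $j>0$. Hence
$$\Tor^B_q(B/\fx^n,M_\Lambda)=(\fx^nG_{q-1}\cap\Omega_q)/\fx^n\Omega_q\qquad\text{for }q\ge1,$$
and \eqref{omega} applies.

(2) Let $b\ge1$. Say that a $B$-module $V$ has property $(P_b)$ if, for all $i,n\ge0$, every $i$-cycle of $K(\X;V)$ with entries in $\fx^{n+b}V$ bounds a chain with entries in $\fx^nV$. The condition is automatic for $i=0$. Each $G_q$ has $(P_1)$, as one sees by taking homogeneous components. In particular $\Omega_s\cong G_s$ has $(P_1)$. We show that if $\Omega_{q+1}$ has $(P_b)$, then $\Omega_q$ has $(P_{a+b})$. It follows that $\Omega_0$ has $(P_{sa+1})$, which is (2).

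Let $i\ge1$, and let $z$ be an $i$-cycle with entries in $\fx^{n+a+b}\Omega_q$. Lift it to a chain $\tilde z$ with entries in $\fx^{n+a+b}G_q$. The entries of $\partial\tilde z$ lie in $\fx^{n+a+b+1}G_q\cap\Omega_{q+1}$. By \eqref{omega} they lie in $\fx^{n+b+1}\Omega_{q+1}$. So $\partial\tilde z=\partial w$ for a chain $w$ with entries in $\fx^{n+1}\Omega_{q+1}$. Then $\tilde z-w$ is a cycle with entries in $\fx^{n+1}G_q$, and it bounds a chain with entries in $\fx^nG_q$. The image of that chain in $K(\X;\Omega_q)$ has boundary $z$.
\end{proof}

We now remove the dependence on the length of the sequence.

\begin{proof}[Proof of Theorem~\ref{main2}]
If $R$ is local we pass to its completion, so we may assume that $R$ is quasi-excellent. Let $d=\dim R$. Choose $c$ and $a$ by Lemmas~\ref{reduction} and~\ref{translate}, applied to the $R[u]$-module $M[u]$ with $s=d$. Put
$$e=c+da+1,\qquad h=(d+1)e+1.$$
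It suffices to prove \eqref{koszulAR} over each ring $R(\pp)$. This is a localization of $R[u]$, and we rename it $R$. If $I=R$, the Koszul complex is exact and there is nothing to prove. Otherwise let $\y=y_1,\dots,y_d$ generate a reduction $J$ of $I$, where zeros are allowed. Let $\M$ be the $I$-adic filtration of $M$.

Let $n\ge q\ge0$. A $q$-cycle of $K(\y;\M)_{n+e}$ has entries in
$$I^{n-q+e}M\subseteq J^{n-q+da+1}M.$$
By Lemma~\ref{translate}(2) it bounds a chain with entries in $J^{n-q}M$, and that chain lies in $K(\y;\M)_n$. So the tower $\{H_q(K(\y;\M)_n)\}_{n\ge q}$ is $e$-null.

Let $s$ now be the length of $\x$. The complex $K(\x,\y;\M)_n$ is the total complex of a double complex. This gives a spectral sequence, natural in $n$,
$$E^1_{k,q}=\textstyle\bigwedge^kR^s\otimes H_q(K(\y;\M)_{n-k})\ \Longrightarrow\ H_{k+q}(K(\x,\y;\M)_n).$$
Only the rows $0\le q\le d$ are nonzero, however large $s$ is. Hence the tower $\{H_i(K(\x,\y;\M)_n)\}_{n\ge i}$ is $(d+1)e$-null. By \eqref{add}, the tower $\{H_i(K(\x;\M)_n)\}_{n\ge i}$ is a direct summand of it, and so it is $(d+1)e$-null too. In particular the map
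$$H_i(K(\x;\M)_{n+i+h})\longrightarrow H_i(K(\x;\M)_{n+i+1})$$
is zero for $n\ge0$. This is \eqref{koszulAR}.
\end{proof}

\section{Applications to syzygies, formal functions and parameter ideals}\label{applications}

We end with three further uses of Lemmas~\ref{reduction} and~\ref{translate}. In the first two, $R$ is local or quasi-excellent, and $d=\dim R$ is finite. As before, we may assume in the proofs that $R$ is quasi-excellent. Let $\ell(I)\le d$ be the largest analytic spread of $I_\pp$ for $\pp\supseteq I$.

\begin{thm}\label{syz}
There is an integer $h$, depending only on $R$, such that the map
$$\Tor^R_i(R/I^{n+h},W)\longrightarrow\Tor^R_i(R/I^n,W)$$
is zero for every proper ideal $I$, all $n\ge0$, all $i>\ell(I)$ and every $R$-module $W$, finitely generated or not. Equivalently, for every free resolution $(G_\bullet,\partial)$ of an $R$-module,
$$I^{n+h}G_i\cap\partial(G_{i+1})\subseteq I^n\partial(G_{i+1})\qquad\text{for }i\ge\ell(I).$$
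\end{thm}

\begin{proof}
Choose $c$ and $a$ for the ring $R[u]$, as a module over itself, so that $a$ works for all $s\le d$. We may work over $\Lambda=R(\pp)$ with $\pp\supseteq I$. There $I$ has a reduction $J=(y_1,\dots,y_s)$ with $s\le\ell(I)$. With the notation of Lemma~\ref{translate}, consider the change of rings spectral sequence
$$E^2_{k,q}=\Tor^\Lambda_k\big(\Tor^B_q(B/\fx^n,\Lambda),W\big)\ \Longrightarrow\ \Tor^B_{k+q}(B/\fx^n,W).$$
It is natural in $n$, and $E^2_{i,0}=\Tor^\Lambda_i(\Lambda/J^n,W)$. The $B$-module $B/\fx^n$ has a filtration whose factors are copies of $B/\fx$, so its projective dimension is at most $s$. Thus only the rows $0\le q\le s$ occur, and $E^\infty_{i,0}=0$ for $i>s$.

For such $i$, the module $E^2_{i,0}$ therefore has a filtration with $s$ factors, each a subquotient of a term with $q\ge1$. Those terms form $a$-null towers by Lemma~\ref{translate}(1). So the tower $\Tor_i^\Lambda(\Lambda/J^n,W)$ is $da$-null. The factorization
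$$\Lambda/I^{n+da+c}\to\Lambda/J^{n+da}\to\Lambda/J^n\to\Lambda/I^n$$
shows that $h=da+c$ works. The second form follows from the identity $\Tor_{i+1}(R/I^n,W)=(I^nG_i\cap\partial G_{i+1})/I^n\partial G_{i+1}$, where $G_\bullet$ resolves $W$.
\end{proof}

\begin{remark}
The range of $i$ cannot be enlarged. Let $(R,\mm)$ be local of dimension $d$, let $I=\mm$, and let $W$ be the injective hull of $R/\mm$. Then $\Tor_d(R/\mm^n,W)$ is the Matlis dual of $\Ext^d(R/\mm^n,R)$. The direct limit of the latter modules is $H^d_\mm(R)\ne0$, so the tower is not $h$-null for any $h$.
\end{remark}

For one fixed ideal, the next result is part of Grothendieck's theorem on formal functions \cite[\S4.1]{EGA}.

\begin{thm}\label{formal}
Let $Y$ be a proper $R$-scheme and $\G$ a coherent sheaf on $Y$. There is an integer $h$ such that, for every ideal $I$ and every $i$, the kernels and the cokernels of the maps
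$$H^i(Y,\G)/I^nH^i(Y,\G)\longrightarrow H^i(Y,\G/I^n\G)$$
form $h$-null towers.
\end{thm}

\begin{proof}
Fix a finite affine cover of $Y$, and choose $c$ for $R[u]$. Choose $a$, with $s=d$, so that it works for the finitely many nonzero $R[u]$-modules $H^j(Y,\G)[u]$, and for the $\OO_Y(U)[u]$-modules $\G(U)[u]$ with $U$ in the cover. By flat base change we may work over $\Lambda=R(\pp)$ and assume that $I$ is proper. Let $J=(y_1,\dots,y_d)$ be a reduction of $I$. Since $I^{n+c}\subseteq J^n\subseteq I^n$, it is enough to show that the towers for $J$ are $2da$-null. Then $h=2da+c$ works.

Take free resolutions of the $B$-modules $B/\fx^n$, of length at most $d$ and with $B$ in degree zero, together with comparison maps. Substitute $y_j$ for $X_j$ to get a tower of complexes $P^n$ of free $\Lambda$-modules. The hypercohomology $\mathbb H^i(Y,P^n\otimes\G)$ is the abutment of two spectral sequences, both natural in $n$. Their second pages are
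$$H_q\big(P^n\otimes H^j(Y,\G)\big)\qquad\text{and}\qquad H^j\big(Y,\mathcal H_q(P^n\otimes\G)\big),$$
where $0\le q\le d$ and $j-q=i$. By Lemma~\ref{translate}(1), the terms with $q\ge1$ form $a$-null towers. For the second page on the right, we apply the lemma on each open set of the cover to see that the sheaves $\mathcal H_q$ form $a$-null towers.

It follows that each of the edge maps
$$H^i(Y,\G)/J^nH^i(Y,\G)\longrightarrow\mathbb H^i(Y,P^n\otimes\G)\longrightarrow H^i(Y,\G/J^n\G)$$
has $da$-null kernel and cokernel. Their composite is the natural map, so its kernel and cokernel are $2da$-null.
\end{proof}

Finally we return to parameter ideals. The proof below uses the annihilators of the lower local cohomology modules. These are the source of the homology multipliers of \cite{AGH}, of the $p$-standard systems of \cite{Cu}, and of the Koszul annihilating sequences of \cite{AHS}. It is well known that every $\mm$-primary ideal contains a parameter ideal of linear type. The content here is the uniform lower bound.

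\begin{thm}\label{linear}
Let $(R,\mm)$ be a local ring of dimension $d\ge1$ with infinite residue field. There is an integer $C$ such that for every $\mm$-primary ideal $I$ there is a parameter ideal $Q$ with
$$I^C\subseteq Q\subseteq I\qquad\text{and}\qquad\rt(Q)=1.$$
\end{thm}

\begin{proof}
Put $\fa_q=\Ann_{\widehat R}H^q_\mm(R)$ for $q<d$, and put $\fa_d=0$. Then $\dim\widehat R/\fa_q\le q$ by \cite[Theorem 8.1.1]{BH}. Let $c$ satisfy Lemma~\ref{reduction} for each of the rings $\widehat R/\fa_q$. Define
$$N_0=0,\qquad N_{j+1}=(j+1)(jN_j+c+1),\qquad C=dN_d+c.$$
Given $I$, choose $y_1,\dots,y_d\in I$ one at a time, and put $x_k=y_k^{N_k}$. We require that:
\begin{enumerate}
\item[(i)] $y_k$ lies in no nonmaximal associated prime of $R/(x_1,\dots,x_j)$, for each $j<k$;
\item[(ii)] $(y_1,\dots,y_q)$ is a reduction of $I$ in $\widehat R/\fa_q$, for each $q\le d$.
\end{enumerate}
Condition (ii) says that $y_1,\dots,y_q$ cut a fiber ring of dimension at most $q$ down to dimension zero. So at each step both conditions are met by avoiding finitely many proper subspaces of $I/\mm I$. Put $Q=(x_1,\dots,x_d)$. Then $I^C\subseteq(y_1,\dots,y_d)^{dN_d}\subseteq Q$.

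Fix $0\le j<d$, and let $U=H^0_\mm(R/(x_1,\dots,x_j))$. By (i), the higher homology of $K(x_1,\dots,x_j;R)$ has finite length. Hence $U$ is the degree zero cohomology of the tensor product of this complex with the \v Cech complex on generators of $\mm$. Taking \v Cech cohomology first, we see that $U$ has a filtration whose $j+1$ factors are subquotients of the modules
$$H_q(x_1,\dots,x_j;H^q_\mm(R)),\qquad0\le q\le j.$$
The $q$-th module is killed by $\fa_q+(x_1,\dots,x_j)\widehat R$. This ideal contains $\fa_q+(y_1,\dots,y_q)^{jN_j+1}$. By (ii) it therefore contains $I^{jN_j+c+1}$. So $I^{N_{j+1}}U=0$.

Let $k>j$, and suppose that $zx_{j+1}x_k\in(x_1,\dots,x_j)$. By (i), the class of $z$ lies in $U$. Since $x_k\in I^{N_{j+1}}$, we get $zx_k\in(x_1,\dots,x_j)$. Thus $x_1,\dots,x_d$ is a $d$-sequence, and $Q$ is of linear type by the theorem of Huneke \cite{Hu1} and Valla \cite{Va}.
\end{proof}

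\end{document}
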